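\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\tp}{top}

\title{Splitting Off Any Set of Vertices of an Eulerian Graph\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any set of vertices of an Eulerian multigraph with $m$ edges, directed or undirected, can be split off in $m^{1+o(1)}$ total time so that every pair of remaining vertices keeps its edge connectivity. The almost-linear time algorithm of Cen, He, Li and Panigrahi (SODA 2023) splits off a single vertex and preserves a single number, the Steiner connectivity. For many vertices, the known running times have a polynomial overhead even when only one connectivity value has to be preserved.

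As a consequence, we obtain an almost-linear time algorithm for the packing theorem of Bang-Jensen, Frank and Jackson. In an Eulerian digraph with root $r$, it finds arc-disjoint $r$-arborescences such that every vertex $v$ lies in $\lambda(r,v)$ of them. For an arbitrary unweighted undirected graph, this gives a linear-size representation of maximum flows from $r$ to all other vertices in almost-linear time.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an Eulerian multigraph and let $T\subseteq V$ be a set of terminals. In the \emph{complete splitting-off} problem, we must pair up the edges at every vertex outside $T$ and shortcut each pair. This turns edge-disjoint trails of $G$ into the edges of a multigraph $H$ on $T$. The requirement is that
\[
\lambda_H(s,t)=\lambda_G(s,t)\qquad\text{for all distinct } s,t\in T,
\]
where $\lambda$ denotes edge connectivity. A solution always exists, by theorems of Lov\'asz~\cite{Lovasz} for undirected graphs and of Frank~\cite{Frank} and Jackson~\cite{Jackson} for digraphs. Throughout, $n=|V|$, and $m$ is the number of edges counted with multiplicity.

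Many applications of splitting-off need to remove many vertices. To pack Steiner trees, one removes all nonterminals~\cite{Kriesell}. To prove the arborescence packing theorem of Bang-Jensen, Frank and Jackson~\cite{BFJ}, one removes all vertices but the root. Such applications extend to non-Eulerian graphs by first doubling or bidirecting the edges.

The known almost-linear time algorithms, however, remove only one vertex. Cen, Li and Panigrahi~\cite{CLP} do so in $\tO(m)$ time while preserving global connectivity.\footnote{The notation $\tO(\cdot)$ omits polylogarithmic factors.} Cen, He, Li and Panigrahi~\cite{CHLP} do so with polylogarithmically many maximum flows while preserving the Steiner connectivity $\min_{s,t\in T}\lambda(s,t)$. For all-pairs connectivity, the algorithm of Lau and Yung~\cite{LY} makes $O(n)$ Gomory--Hu tree computations per vertex. Repeating any of these algorithms for all nonterminals costs a further factor of $n$. Bhalgat, Hariharan, Kavitha and Panigrahi~\cite{BHKP} remove a whole set of vertices while preserving one connectivity value $k$. They take $\tO(m+nk^2)$ time in undirected graphs and $\tO(mk)$ time in digraphs.

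We remove all nonterminals and preserve all pairwise connectivities in almost-linear total time.

\begin{theorem}\label{thm:main}
The complete splitting-off problem on directed or undirected Eulerian multigraphs can be solved in $m^{1+o(1)}$ time by a randomized algorithm that succeeds with high probability. The algorithm outputs the trails as well as $H$.
\end{theorem}

When $|T|=2$, this problem already contains maximum flow in unweighted undirected graphs. Our second result produces maximum flows from one source to all sinks at once.

\begin{theorem}\label{thm:bfj}
Given an Eulerian digraph and a root $r$, we can find arc-disjoint arborescences rooted at $r$ such that every vertex $v\ne r$ lies in $\lambda(r,v)$ of them, in $m^{1+o(1)}$ time with high probability.
\end{theorem}

Theorem~\ref{thm:bfj} applies to any unweighted undirected graph after bidirecting its edges. The arborescences have total size $O(m)$, and for each $v$ the tree paths from $r$ to $v$ add up to a maximum $r$-$v$ flow.

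When only the Steiner connectivity matters, we have a simpler, deterministic algorithm.

\begin{theorem}\label{thm:steiner}
Let $T$ have Steiner connectivity $\tau$ in an Eulerian digraph. Using $O(\log^2 m)$ maximum flows on graphs of size $O(m)$ and $O(m\log^2m)$ further time, we can deterministically split off all nonterminals while preserving $\tau$, and find $\tau$ arc-disjoint arborescences that each contain $T$.
\end{theorem}

In an Eulerian undirected graph, this yields $\tau/2$ edge-disjoint Steiner trees. In an arbitrary undirected graph, it yields $\tau$ Steiner trees that use each edge at most twice.

Our results do not subsume those of~\cite{BHKP,CHLP}. Both papers allow vertices of odd degree among those that are not split off, and~\cite{CHLP} allows polynomially bounded weights. We do not know how to extend Theorem~\ref{thm:main} in either direction.

\subsection{Our Techniques}

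We do not eliminate the vertices one at a time. We start with an arbitrary pairing at all nonterminals and improve it by \emph{swaps}, which exchange the continuations of two trails that meet.

\paragraph{Inserting Terminals.}
Suppose that the trails are already good for a set $S$ of terminals, and that a new terminal $t$ has $k$ arc-disjoint paths to $S$. By swapping along these paths, we can make $k$ different trails visit $t$ without changing the ends of any trail. The time is nearly linear in the length of the paths. We then order the terminals so that all these paths together have length $O(m\log m)$. This proves Theorem~\ref{thm:steiner} (Section~\ref{sec:steiner}).

\paragraph{Chains of Deficient Sets.}
With different requirements, terminals would have to be inserted in decreasing order of requirement, and then their paths can all be long. We therefore use insertion only to get within a factor $1.1$ of the requirements. After that, we keep a set $A$ of terminals that meets every cut that is still deficient, and we remove vertices from $A$ in batches.

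The deficient sets that meet $A$ in a single vertex $c$ have a chain structure: each contains the most demanding terminal of every less demanding one. Hence one flow with nested sources expresses all of their requirements. These sets are also near-minimum cuts, which lets us confine them to a small region around $c$ (Sections~\ref{sec:structure} and~\ref{sec:tops}).

\paragraph{Repair by Minimum-Cost Flow.}
Swapping along an arbitrary flow can damage other cuts. We use a flow that needs as few swaps as possible. Its dual potentials give nested cuts that are tight afterwards, and no cut that is laminar with these loses value. Uncrossing then shows that every requirement met so far is still met (Sections~\ref{sec:repair} and~\ref{sec:correct}).

This solves a single-source version of the problem. A Gomory--Hu tree reduces the all-pairs problem to it (Section~\ref{sec:allpairs}), and a divide and conquer step gives Theorem~\ref{thm:bfj} (Section~\ref{sec:bfj}).

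\subsection{Related Work}

Mader~\cite{Mader} proved the splitting-off theorem for pairwise connectivities in general undirected graphs, and Gabow~\cite{Gabow} gave efficient algorithms for it. Fleischmann, Saranurak, Wang and Zhou~\cite{FSWZ}, building on~\cite{FLSW}, recently showed how to pack $k$ \emph{spanning} arborescences of any unweighted digraph in $m^{1+o(1)}$ time. Their theorem is incomparable with Theorem~\ref{thm:bfj}, which needs an Eulerian digraph but gives every vertex its own connectivity. We do not use their results.

Several of our ingredients come from earlier work. The rerouting in Lemma~\ref{lem:insert} is in the spirit of Pym's linkage theorem~\cite{Pym} and of the flow composition of Conforti, Hassin and Ravi~\cite{CHR}. Lemma~\ref{lem:lc} is Lomonosov's directed form of the Lov\'asz--Cherkassky theorem, computed by the recursion of Ibaraki, Karzanov and Nagamochi~\cite{IKN}. Lemma~\ref{lem:trees} implements the inductive step of~\cite{BFJ}. Locating small cuts with a few trees from a packing is due to Karger~\cite{Karger}. Cen et al.~\cite{CHLP} use a single flow to serve a nested family of demands, and contracting tight cuts is standard in proofs of Mader's theorem.

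\section{Preliminaries}\label{sec:prelim}

An Eulerian orientation of an undirected graph halves every cut, so we work with digraphs only. We assume that the input is weakly connected, since components can be treated separately. Loops are deleted from the input and after contractions.

We write $d(X)$ for the number of arcs leaving $X$. For a vertex $s$ and a set $Y\not\ni s$, $\lambda(s,Y)$ is the maximum number of arc-disjoint paths from $s$ to $Y$. In an Eulerian digraph $d(X)=d(V\setminus X)$, so $d$ is half of an undirected cut function. Two sets $X,Y$ \emph{cross} if $X\cap Y$, $X\setminus Y$ and $Y\setminus X$ are all nonempty.

\begin{fact}[Submodularity and posi-modularity]\label{fact:sub}
In an Eulerian digraph, both $d(X\cap Y)+d(X\cup Y)$ and $d(X\setminus Y)+d(Y\setminus X)$ are at most $d(X)+d(Y)$.
\end{fact}

A set $X$ is \emph{linked} to $s\in X$ if $d(Y)\ge d(X)$ whenever $s\in Y\subseteq X$. Fact~\ref{fact:sub} gives the following.

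\begin{fact}\label{fact:linked}
Let $X$ be linked to $s$. If $s\in Z$ then $d(Z\cup X)\le d(Z)$, and otherwise $d(Z\setminus X)\le d(Z)$.
\end{fact}

We use three known results.
\begin{itemize}
\item An integral minimum-cost flow, with polynomially bounded integer capacities and costs, can be computed deterministically in $m^{1+o(1)}$ time~\cite{CKL,vdB}.
\item A Gomory--Hu tree of an undirected graph can be computed deterministically in $m^{1+o(1)}$ time~\cite{GH}. This is a tree on $V$, each edge weighted by the value of the cut it defines, in which a lightest edge on the $s$-$t$ path defines a minimum $s$-$t$ cut.
\item A connected undirected graph has $O(n^{2\alpha})$ cuts within a constant factor $\alpha$ of the minimum~\cite{KS}.
\end{itemize}

\subsection{Transition Systems}

\begin{definition}[Transition system]
Let $S\subseteq V$ be such that every vertex outside $S$ has equal in- and out-degree. A \emph{transition system} $\sigma$ gives, at each $z\notin S$, a bijection from the arcs entering $z$ to the arcs leaving $z$. The pairs $(e,\sigma(e))$ are its \emph{transitions}.

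Following $\sigma$ partitions the arcs into \emph{trails}, which meet $S$ exactly at their two ends, and \emph{closed orbits}, which avoid $S$. The \emph{split graph} $H(\sigma,S)$ has vertex set $S$ and one arc for each trail. A trail with equal ends is a \emph{loop}.
\end{definition}

If $G$ is Eulerian then so is $H(\sigma,S)$, and its connectivities are at most those of $G$. A \emph{swap} of two arcs $e,g$ with the same head exchanges $\sigma(e)$ and $\sigma(g)$.

We store each trail and closed orbit as a sequence in a balanced search tree. A swap then takes $O(\log m)$ time. So does finding the trail of an arc, its position on that trail, and the first and last arcs of the trail. Adding a vertex $t$ to $S$ takes $O(d(t)\log m)$ time.

\begin{fact}\label{fact:loop}
Suppose that $e$ lies on a loop at $t$. A swap of $e$ with another arc $g$ either leaves the split graph unchanged, or replaces the loop and an arc $(a,b)$ with $a,b\ne t$ by $(a,t)$ and $(t,b)$.
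\end{fact}
\begin{proof}
If $g$ is on the same loop or on a closed orbit, the loop sheds or absorbs a closed orbit. If $g$ is on another trail from $a$ to $b$, the two new trails run from $a$ to $t$ and from $t$ to $b$. This changes the split graph only if $a,b\neq t$.
\end{proof}

\begin{definition}[Pinching]
To \emph{insert} a new vertex $t$ into a digraph by \emph{pinching} $p$ arcs is to replace each of them, $(a,b)$, by $(a,t)$ and $(t,b)$. For this purpose, loops can be added and deleted freely.
\end{definition}

Adding $t$ to $S$ inserts it into the split graph by pinching the trails that visit $t$. Any subsequent swaps as in Fact~\ref{fact:loop} only add to the list of pinched arcs.

\begin{fact}\label{fact:pinch}
If $H'$ arises from $H$ by inserting $t$, then $d_{H'}(Y)\ge d_H(Y\setminus\{t\})$ for every $Y$. Hence after a sequence of insertions, each pinching at least $k$ arcs, every nonempty set of inserted vertices has cut value at least $k$.
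\end{fact}
\begin{proof}
One of the two halves of a pinched arc leaving $Y\setminus\{t\}$ leaves $Y$. For the second claim, apply the first repeatedly, starting from the earliest vertex of the set.
\end{proof}

\section{Algorithm for Steiner Splitting-Off}\label{sec:steiner}

In this section we prove Theorem~\ref{thm:steiner}, in a form that we reuse later.

\subsection{Inserting One Terminal}

\begin{lemma}\label{lem:insert}
Let $t\in S$. Let $Q_1,\dots,Q_k$ be walks from $t$ to $S\setminus\{t\}$, of total length $\ell$, that have no internal vertex in $S$ and together use no arc twice. In $O(\ell\log m)$ time, using only swaps as in Fact~\ref{fact:loop}, we can ensure that at least $k$ non-loop trails leave $t$.
\end{lemma}
\begin{proof}
Let $\Gamma_j$ be the trail that currently begins with the first arc of $Q_j$. We maintain a prefix of $Q_j$ that is also a prefix of $\Gamma_j$. Initially it consists of one arc.

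Suppose that some $\Gamma_j$ is a loop. Then the prefix is not all of $Q_j$. Let $e$ be its last arc and let $f$ be the next arc of $Q_j$. If $\sigma(e)\ne f$, swap $e$ and $\sigma^{-1}(f)$. Then add $f$ to the prefix.

The swap destroys no transition inside a prefix, because $e$ was last in its prefix and $f$ was in none. At most two trails change, so the list of loops is easy to maintain. After at most $\ell$ steps, no $\Gamma_j$ is a loop.
\end{proof}

\begin{lemma}\label{lem:lc}
Let $G$ be weakly connected, with equal in- and out-degree at every vertex outside $S$, where $|S|\ge2$. We can compute a transition system without closed orbits in which $\lambda(s,S\setminus\{s\})$ non-loop trails leave each $s\in S$. This takes $O(\log m)$ maximum flows on graphs of size $O(m)$ and $O(m\log m)$ further time.
\end{lemma}
\begin{proof}
We first allow closed orbits, and for this part we do not need connectedness. An arc joining two terminals is a trail by itself, so we set such arcs aside. If $|S|\le3$, apply Lemma~\ref{lem:insert} to each $s$ in turn, using a maximum flow. By Fact~\ref{fact:loop}, no terminal ever loses a non-loop trail.

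Otherwise, divide $S$ evenly into $S_1$ and $S_2$. Let $X$ minimize $d(X)$ subject to $X\cap S=S_1$. Since $d(X)-d(V\setminus X)$ is the same for all such sets, $X$ also minimizes $d(V\setminus X)$. Contract $V\setminus X$ into a new terminal $x_1$ to get $G_1$, and $X$ into $x_2$ to get $G_2$. Recurse on both and combine the transitions.

By the choice of $X$, $\lambda_{G_i}(x_i,S_i)$ is the out-degree of $x_i$. So every trail of $G_i$ that leaves $x_i$ ends in $S_i$. Hence a trail of $G_1$ from $s\in S_1$ to $x_1$ continues in $G$ to $S_2$, and non-loop trails from $s$ remain non-loop. Contraction does not decrease $\lambda(s,S\setminus\{s\})$, so there are enough of them. The same holds for $S_2$.

The recursion has depth $O(\log m)$. At each depth, a nonterminal belongs to one instance. So an arc that has not been set aside belongs to at most two, and the flows at one depth can be computed together.

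Finally, search the graph along the trails, and splice in each closed orbit by a swap when it is first met. This does not change the split graph.
\end{proof}

\subsection{Ordering the Terminals}

\begin{lemma}\label{lem:batch}
Suppose that $k$ non-loop trails have been chosen out of each vertex of a nonempty set $S'\subseteq S$. In $O(k|S'|)$ time we can find $B\subseteq S'$ with $|B|\ge|S'|/20$ such that each vertex of $B$ has at most $k/5$ chosen trails ending in $B$.
\end{lemma}
\begin{proof}
Color $S'$ with ten colors, one vertex at a time. Give each vertex the color that makes the fewest chosen trails between it and earlier vertices monochromatic. In total at most $k|S'|/10$ trails are monochromatic. So at least half of the vertices have at most $k/5$ monochromatic trails leaving them. Let $B$ be the largest color class among these vertices.
\end{proof}

\begin{lemma}\label{lem:uniform}
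Let $G$ be Eulerian and let $\sigma$ be a transition system for $K\subseteq V$. Let $C\subseteq V\setminus K$ and $k_0=\min_{t\in C}\lambda(t,K)$. We can modify $\sigma$ so that the new $H(\sigma,K\cup C)$ arises from the old $H(\sigma,K)$ by an explicit sequence of insertions, each pinching at least $k_0$ arcs. This takes $O(\log^2m)$ maximum flows on graphs of size $O(m)$ and $O(m\log^2m)$ further time.
\end{lemma}
\begin{proof}
Contract $K$ into a vertex $r$, and start with $S=C\cup\{r\}$. While $|S|>1$, do the following.

Apply Lemma~\ref{lem:lc} to $S$, obtaining an auxiliary transition system. Let $k\ge k_0$ be the least number of non-loop trails leaving a vertex of $S\setminus\{r\}$, and choose $k$ such trails out of each of these vertices. At least half of the vertices of $S\setminus\{r\}$ are entered by at most $2k$ chosen trails. Apply Lemma~\ref{lem:batch} to them to get $B$.

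Call a chosen trail \emph{direct} if it ends outside $B$. Each $s\in B$ has at least $4k/5$ direct trails. For $t,s\in B$, let $a(t,s)\le k/5$ be the number of chosen trails from $t$ to $s$. Extend these trails by the $a(t,s)$ shortest direct trails of $s$. This gives each $t\in B$ a family of $k$ walks to $S\setminus B$ that use no arc twice and do not return to $t$.

Let $\ell(s)$ be the total length of the chosen trails out of $s$. The extensions at $s$ have total length at most
\[
\sum_{t}a(t,s)\cdot\frac{\ell(s)}{4k/5}\le\frac52\,\ell(s).
\]
So the walks of all $t\in B$ have total length $O(m)$. Now remove $B$ from $S$.

There are $O(\log m)$ such rounds. Afterwards, return to $\sigma$ and make the vertices of $C$ terminals in the reverse order of their removal. When $t$ is added, its walks end at earlier terminals. Cut each walk at the first earlier terminal that it meets and apply Lemma~\ref{lem:insert}. All the walks together have length $O(m\log m)$.
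\end{proof}

\subsection{From Insertions to Arborescences}

\begin{lemma}\label{lem:trees}
Let a digraph with $m$ arcs be built from a single vertex $r$ by inserting $t_1,\dots,t_q$. Suppose that $t_i$ pinches at least $k_i$ arcs, where $k_1\ge\dots\ge k_q$. Given the insertions, we can find arc-disjoint $r$-arborescences such that each $t_i$ lies in at least $k_i$ of them, in $\tO(m)$ time with high probability. If all $k_i$ equal $k$, we find $k$ spanning arborescences deterministically in $O(m\log m)$ time.
\end{lemma}
\begin{proof}
Use $k_1$ colors, one for each arborescence. Initially each color contains only $r$. For each color, keep its vertices in a linear order, stored in a balanced search tree, in which all its arcs point forward.

Consider the insertion of $t=t_i$. For each color that occurs among the pinched arcs, all the outgoing halves keep that color. Of the incoming halves, only the one with the earliest tail keeps it, and $t$ is placed immediately after that tail. The color is still an arborescence. The remaining incoming halves are uncolored.

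If $t$ now has $j$ colors, then at least $k_i-j$ arcs entering $t$ are uncolored. While $j<k_i$, take such an arc $(a,t)$. Its tail has at least $k_i$ colors, so it has one that $t$ lacks. Give the arc this color and place $t$ after $a$.

A random color of $a$ is suitable with probability at least $1-j/k_i$, so the expected number of trials for $t$ is $O(k_i\log (k_i+1))$. If all $k_i$ are equal, every missing color is suitable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
Apply Lemma~\ref{lem:uniform} with $K=\{r\}$ for some $r\in T$, with $C=T\setminus\{r\}$, and with any $\sigma$. By Fact~\ref{fact:pinch}, the split graph has connectivity $\tau$. Apply Lemma~\ref{lem:trees} to it. In each color, replace the arcs by their trails and take a search tree from $r$.
\end{proof}

\section{Algorithm for Single-Source Splitting-Off}\label{sec:rooted}

A \emph{tight instance} consists of an Eulerian digraph $G$, a root $r$, and terminals $T\not\ni r$ such that $\lambda(r,t)=d(t)$ for every $t\in T$. We write $k_t=d(t)$.

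\begin{theorem}\label{thm:rooted}
For a tight instance, we can find a transition system whose split graph $H$ on $T\cup\{r\}$ has $\lambda_H(r,t)=k_t$ for all $t\in T$, in $m^{1+o(1)}$ time with high probability.
\end{theorem}

Divide the terminals into $O(\log m)$ classes according to $\lfloor\log_{1.1}k_t\rfloor$, and process the classes from highest to lowest. Fix the current class $C$, and let $k=\min_{t\in C}k_t$. Then $k\le k_t\le1.1k$ on $C$, and $k|C|\le m$.

Let $K$ consist of $r$ and all higher classes. The lower classes count as nonterminals for now. We assume that $H(\sigma,K)$ gives each terminal of $K$ its required connectivity to $r$. Our goal is to achieve the same for $H=H(\sigma,K\cup C)$.

For $A\subseteq C$ and a nonempty set $Y\subseteq(K\cup C)\setminus\{r\}$, define
\[
R_A(Y)=\begin{cases}k&\text{if $Y\subseteq C$ and $Y\cap A\ne\emptyset$,}\\ \max_{t\in Y}k_t&\text{otherwise.}\end{cases}
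\]
A set $Y$ \emph{violates} $R_A$ if $d_H(Y)<R_A(Y)$, and $H$ \emph{satisfies} $R_A$ if no set violates it.

We begin by applying Lemma~\ref{lem:uniform}. By Fact~\ref{fact:pinch}, $H$ then satisfies $R_C$. We want it to satisfy $R_\emptyset$. The algorithm works in rounds. A round starts with a split graph $H_0$ that satisfies $R_A$, and ends with one that satisfies $R_{A'}$ for a set $A'$ with $|A'|\le0.97|A|$. We write $d_0$ for the cut function of $H_0$. A round has three parts:
\begin{enumerate}
\item[(a)] Choose a batch $B\subseteq A$ and a small region for each $c\in B$ (Section~\ref{sec:structure}).
\item[(b)] Find the chain of requirements that belongs to each $c\in B$ (Section~\ref{sec:tops}).
\item[(c)] Repair these chains one after another (Section~\ref{sec:repair}).
\end{enumerate}

\subsection{Structure of Deficient Sets}\label{sec:structure}

The digraph $H_0/K$, in which $K$ is contracted into $r$, has connectivity at least $k$. Use Theorem~\ref{thm:steiner} to find $k$ arc-disjoint spanning $r$-arborescences in it, and sample $L=\Theta(\log m)$ of them independently. Regard the samples as undirected forests on $C$.

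\begin{fact}\label{fact:guide}
With high probability, every nonempty $Y\subseteq C$ with $d_0(Y)\le1.1k$ induces a connected subgraph of some sampled forest.
\end{fact}
\begin{proof}
Every arborescence enters $Y$, so at least $0.9k$ of them enter it exactly once. The set $Y$ is connected in each of these. There are only $O(|C|^{2.2})$ such sets $Y$, so a union bound applies.
\end{proof}

We assume from now on that this event holds. Let $b=\lceil100L|C|/|A|\rceil$. From each forest, delete at most $|C|/b$ vertices so that all components have fewer than $b$ vertices. To do so, repeatedly delete a deepest vertex whose remaining subtree has at least $b$ vertices. Let $\Sigma$ be the set of all deleted vertices, so that $|\Sigma|\le|A|/100$. Put $A^+=A\cup\Sigma$. Since $R_{A^+}\le R_A$, the graph $H_0$ satisfies $R_{A^+}$.

Apply Lemma~\ref{lem:lc} to $H_0/K$ with terminal set $A^+\cup\{r\}$. Then apply Lemma~\ref{lem:batch} to $A\setminus\Sigma$ to get the batch $B$. Put $A'=A^+\setminus B$, so that
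\[
|A'|\le1.01|A|-0.99|A|/20\le0.97|A|.
\]
Each vertex of $B$ has at least $0.8k$ trails to $A'\cup\{r\}$, and all these trails are arc-disjoint. Hence
\begin{equation}\label{eq:batch}
d_0(Y)\ge0.8k\,|Y\cap B|\qquad\text{for all }Y\subseteq C\setminus A'.
\end{equation}

For $c\in B$, take the component containing $c$ in each sampled forest after deleting $\Sigma$. The \emph{region} $N_c$ is the union of these components, minus $A^+\setminus\{c\}$. Then
\begin{equation}\label{eq:size}
\sum_{c\in B}k|N_c|\le k|A|Lb=O(m\log^2m).
\end{equation}

Fix a total order $\prec$ on $C$ along which $k_t$ is nondecreasing, and let $\tp(Y)$ be the largest element of $Y$.

\begin{definition}[Deficient sets]
A nonempty set $Y\subseteq C\setminus A'$ is \emph{deficient} if $d_0(Y)<k_{\tp(Y)}$. For $c\in B$, let $P_c$ be the set of tops of the deficient sets that contain $c$.
\end{definition}

\begin{lemma}\label{lem:structure}
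The deficient sets have the following properties.
\begin{enumerate}
\item[(i)] Each contains exactly one $c\in B$, and is contained in $N_c$.
\item[(ii)] Two that contain different vertices of $B$ are disjoint.
\item[(iii)] A deficient set $Y\ni c$ contains every $t\in P_c$ with $t\preceq\tp(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A deficient set meets $B$ because $H_0$ satisfies $R_{A^+}$. Its value is less than $1.1k$, so by~\eqref{eq:batch} it contains only one vertex $c$ of $B$. It avoids $\Sigma$ and is connected in a sampled forest, so it lies in $N_c$.

(ii) If two such sets $Y,Y'$ intersect, then $d_0(Y\cup Y')\le d_0(Y)+d_0(Y')-k<1.2k$. This contradicts~\eqref{eq:batch}.

(iii) Let $t=\tp(Y')\prec\tp(Y)$ for a deficient set $Y'\ni c$, and suppose that $t\notin Y$. Then $t\in Y'\setminus Y$ and $\tp(Y)\in Y\setminus Y'$. Both differences avoid $A^+$, so
\[
d_0(Y\setminus Y')+d_0(Y'\setminus Y)\ge k_{\tp(Y)}+k_t>d_0(Y)+d_0(Y').
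\]
This contradicts Fact~\ref{fact:sub}.
\end{proof}

\subsection{Algorithm for Finding the Chains}\label{sec:tops}

\begin{lemma}\label{lem:tops}
The set $P_c$ can be found using Gomory--Hu tree computations on graphs of total size $O(k|N_c|\log m)$.
\end{lemma}
\begin{proof}
An instance of the recursion is a contraction of $H_0$ with a root $\rho$ and a set of candidates. A candidate $t$ is \emph{exposed} if some set $Y\ni t$ with $d(Y)<k_t$ avoids $\rho$ and all candidates above $t$. Initially, everything outside $N_c$ is contracted into $\rho$, and all vertices of $N_c$ are candidates. The exposed candidates are then exactly $P_c$.

In every instance, a set $Y\not\ni\rho$ that contains a candidate $t$ and has $d(Y)<k_t$ is the image of a deficient set. So it contains the image of $c$.

A single candidate is tested directly. Otherwise, divide the candidates into an upper and a lower half. Contract the upper half into $\rho$ and compute a Gomory--Hu tree. Keep a lower candidate $t$ if its minimum cut from $\rho$ has value less than $k_t$. The other lower candidates are not exposed. If none is kept, recurse on the upper half only.

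The sides away from $\rho$ of the tree cuts of the kept candidates form a laminar family, and they all contain the image of $c$. Let $X$ be the largest of them. It contains all kept candidates, and it is a minimum cut between some kept candidate $s$ and the contracted root. We form two instances.

The first has the kept candidates, and everything outside $X$ is contracted into $\rho$. If $Y$ exposes a kept candidate, then so does $Y\cap X$, because $d(Y\cup X)\ge d(X)$. Conversely, let $Y$ expose $t$ in the new instance. Then $Y$ contains no discarded candidate $t'\succ t$, since otherwise $d(Y)<k_t\le k_{t'}$ and $t'$ would have been kept.

The second has the upper candidates, with their contraction undone, and $X$ is contracted into one vertex. The set $X$ is linked to $s$, and it contains neither $\rho$ nor an upper candidate. So by Fact~\ref{fact:linked}, the exposed upper candidates do not change.

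The recursion has depth $O(\log m)$ and at most $|N_c|$ instances at each depth. Two sibling instances together have one more non-root vertex than their parent. Every non-root vertex has out-degree at most $1.1k$. So the instances at one depth have total size $O(k|N_c|)$.
\end{proof}

\subsection{Repairing a Chain by Minimum-Cost Flow}\label{sec:repair}

Nothing needs to be done for $c$ if $P_c=\emptyset$. For the other $c\in B$, let $Z_c=P_c\cup\{c\}$. By Lemma~\ref{lem:structure}(ii), these sets are disjoint. Remove from each $N_c$ all sets $Z_{c'}$ with $c'\ne c$. By the same lemma, $N_c$ still contains every deficient set that contains $c$.

We first limit the places where swaps can occur. In $G$, contract $K$ and each $Z_c$, and apply Lemma~\ref{lem:lc} with these contracted vertices as terminals. Call the resulting trails \emph{auxiliary}. An arc of $G$ is \emph{marked} for $c$ if it has an end in $N_c$, or if it lies on an auxiliary trail with an end in $Z_c$. An auxiliary trail has two ends, so by~\eqref{eq:size} there are $O(m\log^2m)$ marks in total.

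\paragraph{The Network.}
Fix $c$ and let $\sigma$ be the current transition system. Write $P_c=\{t_1\prec\dots\prec t_p\}$ and $S_j=\{c,t_1,\dots,t_j\}$. The network has a node for each vertex of $N_c$, and a sink that stands for all other vertices of $K\cup C$. Its remaining nodes and its links are as follows. Capacities are infinite and costs are zero unless stated otherwise.
\begin{enumerate}
\item Each arc $e$ of $G$ has two nodes and a link $e^-\to e^+$ of capacity one. If the tail $u$ of $e$ is in $K\cup C$, add $u\to e^-$. If its head $v$ is in $K\cup C$, add $e^+\to v$.
\item Each transition $(e,\sigma(e))$ has a link $e^+\to\sigma(e)^-$.
\item Each $z\notin K\cup C$ has a node. Add a link $e^+\to z$ of cost one for each marked $e$ entering $z$, and a link $z\to f^-$ for each marked $f$ leaving $z$.
\item There are sources $a_1,\dots,a_p$. The supply of $a_1$ is $k_{t_1}$, and for $j>1$ the supply of $a_j$ is $k_{t_j}-k_{t_{j-1}}$. Add $a_1\to c$, all links $a_j\to t_j$, and all links $a_j\to a_{j-1}$.
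\end{enumerate}

\begin{lemma}\label{lem:feasible}
All supplies can be routed to the sink.
\end{lemma}
\begin{proof}
Let $U\supseteq Z_c$ be a minimum cut of $G$ separating $Z_c$ from $K$ and the other sets $Z_{c'}$. There are $d(U)$ non-loop auxiliary trails out of $Z_c$. So each of them leaves $U$ exactly once, and no other trail leaves $U$. There are no closed orbits, so every arc with its tail in $U$ is marked.

Every set $X$ with $S_j\subseteq X\subseteq U$ has $d_G(X)\ge\lambda(t_j,r)=k_{t_j}$, which is the total supply of $a_1,\dots,a_j$. By the max-flow min-cut theorem, the supplies can be routed out of $U$ on arcs with their tails in $U$. Continue each unit along the auxiliary trail that contains the arc on which it leaves $U$. These routes use each arc at most once, use only marked arcs, and end at terminals outside $N_c$. Cut each route at the first such terminal. The result is a feasible flow in the network.
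\end{proof}

Compute an integral minimum-cost flow, and remove any flow cycles. At each node $z$, pair the arcs $e$ that send flow into $z$ with the arcs $f$ that receive flow from $z$. For each pair, swap $e$ and $\sigma^{-1}(f)$. This is the \emph{repair} of $c$. The proof below shows that these swaps involve distinct transitions.

\begin{lemma}\label{lem:repair}
Let $d$ and $d'$ be the cut functions of the split graph before and after the repair of $c$. Suppose that $d(Y)>0$ for all nonempty $Y\subseteq C$. Then there is a nonempty nested family $\mathcal W$ of subsets of $N_c$ such that the following hold.
\begin{enumerate}
\item[(i)] $d'(Y)\ge k_{t_j}$ whenever $S_j\subseteq Y\subseteq N_c$.
\item[(ii)] $d'(Y)\ge d(Y)$ for every $Y\subseteq K\cup C$ that crosses no member of $\mathcal W$.
\item[(iii)] For each $W\in\mathcal W$ there is $j\ge1$ with $S_j\subseteq W$ and $d'(W)=k_{t_j}$.
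\end{enumerate}
\end{lemma}
\begin{proof}
By optimality, there are integer potentials $\pi$ with the following properties. An unsaturated link $x\to y$ has $\pi(y)\le\pi(x)+\mathrm{cost}(x,y)$, and a link carrying flow has $\pi(y)\ge\pi(x)+\mathrm{cost}(x,y)$. Potentials do not decrease along the flow. We can therefore cap them at the potential $\pi^*$ of the sink without losing these properties. Let $\mathcal W$ consist of the nonempty sets
\[
W_i=\{v\in N_c:\pi(v)\le i\},\qquad i<\pi^*.
\]
We deal with the case that there are no such sets at the end.

\emph{The swaps.} Consider a pair $e,f$ at $z$, and let $g=\sigma^{-1}(f)$. Then
\begin{equation}\label{eq:swap}
\pi(\sigma(e)^-)\le\pi(e^+)=\pi(z)-1,\qquad \pi(z)=\pi(f^-)\le\pi(g^+).
\end{equation}
So $\sigma(e)$ receives no flow from $z$, and $g$ sends none to $z$. In particular, the swaps involve distinct transitions. By the unit capacities of $e$ and $f$, neither $\sigma(e)$ nor $g$ carries any flow. The new transitions are $(e,f)$ and $(g,\sigma(e))$.

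It follows that every new trail or closed orbit is of one of two kinds. Either all its arcs carry flow and $\pi$ is nondecreasing along it, or none does and $\pi$ is nonincreasing along it. In particular, the flow is a union of new trails. The supplies of $a_1,\dots,a_j$ enter at vertices of $S_j$, which proves~(i).

\emph{Proof of (ii).} Let $Y$ be nonempty, and let $i$ be the largest potential of a vertex of $Y$. Since $Y$ does not cross $W_{i-1}$, it contains all or none of the terminals of potential less than $i$.

We extend $Y$ to a set $\hat Y$ that also contains some of the nodes $e^\pm$. Nodes of potential above $i$ are excluded. Nodes of potential below $i$ are all included or all excluded, in agreement with the terminals. The nodes of potential $i$ on a new trail form an interval. If an end of the trail has potential $i$, give the interval the membership of one such end. Exclude all other nodes of potential $i$.

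Along a new trail, membership in $\hat Y$ changes once if $Y$ separates its ends, and otherwise never. Along a new closed orbit, $\pi$ is constant and membership never changes. So there are exactly $2d'(Y)$ changes in total.

The two old and two new transitions of a swap form a $4$-cycle. By~\eqref{eq:swap}, one of the old transitions lies entirely below $i$ or entirely above $i$. So $\hat Y$ cuts at most one old transition. It cuts an even number of edges of the $4$-cycle, and hence at least as many new transitions as old ones. Therefore membership changes at most $2d'(Y)$ times along the old trails, and $d(Y)\le d'(Y)$.

\emph{Proof of (iii).} We have $\pi(a_{j-1})\le\pi(a_j)$ and $\pi(t_j)\le\pi(a_j)$, and also $\pi(c)\le\pi(a_1)$. So the sources of potential at most $i$ are $a_1,\dots,a_j$ for some $j\ge0$, and $S_j\subseteq W_i$ if $j\ge1$. Every new trail leaving $W_i$ carries flow, and no flow enters the nodes of potential at most $i$. Hence $d'(W_i)$ is the total supply of $a_1,\dots,a_j$. If $W_i$ is nonempty, this value is positive by~(ii). So $j\ge1$ and $d'(W_i)=k_{t_j}$.

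Finally, suppose that all the sets $W_i$ are empty. Then all flow runs at potential $\pi^*$, so there are no swaps and the split graph is unchanged. In this case we call the repair \emph{trivial} and, as an exception, take $\mathcal W=\emptyset$. Properties (i)--(iii) still hold.
\end{proof}

\subsection{Correctness and Running Time}\label{sec:correct}

Let $B=\{c_1,\dots,c_{|B|}\}$, and repair these vertices in order. Let $H_i$ be the split graph after $c_i$ has been handled, with cut function $d_i$, and let $A_i=A^+\setminus\{c_1,\dots,c_i\}$. The regions and chains were computed in $H_0$, so we must show that earlier repairs do not invalidate them.

\begin{lemma}\label{lem:correct}
For every $i$, the graph $H_i$ satisfies $R_{A_i}$.
\end{lemma}
\begin{proof}
This holds for $i=0$. Assume that it holds for all indices below $i$.

\emph{Claim: a set $Y$ that violates $R_{A_i}$ in $H_{i-1}$ is deficient and contains $c_i$.}

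Since $Y$ does not violate $R_{A_{i-1}}$, we have $c_i\in Y\subseteq C\setminus A_i$ and $d_{i-1}(Y)<k_{\tp(Y)}\le1.1k$. Put $Y_{i-1}=Y$, and define $Y_{h-1}$ from $Y_h$ for $h=i-1,\dots,1$ as follows.

If step $h$ made no swaps, put $Y_{h-1}=Y_h$. Otherwise, let $W$ be the largest member of the family $\mathcal W$ of that step. Then $W\cap A^+=\{c_h\}$ and $d_h(W)\le1.1k$. If $Y_h\cap W=\emptyset$, put $Y_{h-1}=Y_h$. Then $d_{h-1}(Y_{h-1})\le d_h(Y_h)$ by Lemma~\ref{lem:repair}(ii). If $Y_h\cap W\ne\emptyset$, put $Y_{h-1}=Y_h\cup W$. The same lemma gives
\[
d_{h-1}(Y_{h-1})\le d_h(Y_h\cup W)\le d_h(Y_h)+d_h(W)-d_h(Y_h\cap W)\le d_h(Y_h)+0.1k.
\]

Suppose that the last case occurs $u$ times. Then $Y_0\subseteq C\setminus A'$ contains at least $u+1$ vertices of $B$. By~\eqref{eq:batch},
\[
0.8k(u+1)\le d_0(Y_0)<1.1k+0.1ku,
\]
which forces $u=0$. Thus $d_0(Y)\le d_{i-1}(Y)<k_{\tp(Y)}$, proving the claim.

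If $P_{c_i}=\emptyset$, the claim finishes the induction step. Otherwise, let $\mathcal W$ be the family given by the repair of $c_i$, and write $R=R_{A_i}$. Suppose that some set violates $R$ in $H_i$. Choose such a set $Y$ that crosses as few members of $\mathcal W$ as possible.

Suppose that $Y$ crosses $W\in\mathcal W$. By Lemma~\ref{lem:repair}(iii), $d_i(W)=k_t$ for some $t\in W$. Also $W\subseteq C\setminus A_i$. If $Y\subseteq C\setminus A_i$ and $\tp(Y)\in W$, then $R(Y\cap W)=R(Y)$ and $R(Y\cup W)\ge k_t$. In every other case, both $R(Y\cup W)$ and $R(Y\setminus W)$ are at least $R(Y)$, and whichever of $Y\cap W$ and $W\setminus Y$ contains $t$ has requirement at least $k_t$. In all cases,
\[
d_i(Y)+d_i(W)<\max\{R(Y\cap W)+R(Y\cup W),\ R(Y\setminus W)+R(W\setminus Y)\}.
\]
By Fact~\ref{fact:sub}, one of these four sets violates $R$. None of them crosses $W$. A member of $\mathcal W$ that does not cross $Y$ either contains $Y\cup W$ or lies inside $Y\cap W$ or $W\setminus Y$, so it crosses none of them either. This contradicts the choice of $Y$.

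Hence $Y$ crosses no member of $\mathcal W$. By Lemma~\ref{lem:repair}(ii), it violates $R$ in $H_{i-1}$ as well. By the claim and Lemma~\ref{lem:structure}, we have $\tp(Y)=t_j$ and $S_j\subse Y\subseteq N_{c_i}$ for some $j$. Lemma~\ref{lem:repair}(i) now gives $d_i(Y)\ge k_{t_j}=R(Y)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}]
By Lemma~\ref{lem:correct}, each round ends with a split graph that satisfies $R_{A'}$. After $O(\log m)$ rounds it satisfies $R_\emptyset$, and we move on to the next class.

It remains to bound the time for one round. We never build the full network of Section~\ref{sec:repair}. An unmarked arc has one link in and one link out, so each run of unmarked arcs can be replaced by a single link. Trails and orbits without marked arcs can be omitted. To build this smaller network, sort the marked arcs by their current trail and position, using the search trees. Its size is linear in the number of marked arcs.

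So the minimum-cost flow instances of a round have total size $O(m\log^2m)$. By Lemma~\ref{lem:tops} and~\eqref{eq:size}, the Gomory--Hu instances have total size $O(m\log^3m)$. The rest of the round takes $O(\log^2m)$ maximum flows and $\tO(m)$ time. There are $O(\log^2m)$ rounds over all classes, so the total time is $m^{1+o(1)}$.
\end{proof}

\section{Algorithm for All-Pairs Splitting-Off}\label{sec:allpairs}

We now reduce Theorem~\ref{thm:main} to tight instances.

Compute a Gomory--Hu tree of $G$. Scan its edges from heaviest to lightest, and contract each edge unless both of its current ends already contain a terminal. The result is a tree whose nodes are sets $V_c$, one for each terminal $c$. Each remaining edge $cc'$ was a lightest edge on the original tree path from $c$ to $c'$. So its side $X_{cc'}$ containing $c$ satisfies $d(X_{cc'})=\lambda(c,c')$.

For $c\in T$, form $G_c$ by contracting $X_{c'c}$ into a terminal, for every neighbor $c'$ of $c$ in the tree. Since these sets are minimum cuts, $G_c$ with root $c$ is a tight instance. Apply Theorem~\ref{thm:rooted} to every $G_c$. Each nonterminal of $G$ appears uncontracted in exactly one of them. So together they define a transition system $\sigma$ for $T$, and we output its trails.

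\begin{proof}[Proof of Theorem~\ref{thm:main}]
Root the tree and charge each edge to its child terminal. This shows that $\sum_{cc'}\lambda(c,c')\le m$. Hence the graphs $G_c$ have total size $O(m)$, and the running time is $m^{1+o(1)}$.

For correctness, replace every nonterminal of $G$ by one vertex for each of its transitions. The resulting graph has the same terminal connectivities as $H(\sigma,T)$. From now on, $d$ refers to this graph, and the sets $X_{cc'}$ contain all copies of their vertices. Their cut values are unchanged.

We claim that $X_{cc'}$ is linked to $c$, by induction on the number of terminals in it. Let $c\in Y\subseteq X_{cc'}$. Apply the induction hypothesis and Fact~\ref{fact:linked} to $X_{c''c}$, for each neighbor $c''\ne c'$ of $c$. Without increasing $d(Y)$, we may thus assume that $Y$ contains or avoids each of these sets. Then $Y$ separates $c$ from the contracted vertex $X_{c'c}$ in $G_c$, with its nonterminals replaced as above. Theorem~\ref{thm:rooted} gives $d(Y)\ge d(X_{cc'})$, proving the claim.

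Now let $Z$ contain $c$ but not its neighbor $c'$. By Fact~\ref{fact:linked} and the claim,
\[
d(Z)\ge d(Z\setminus X_{c'c})\ge d(X_{cc'})=\lambda_G(c,c').
\]
So adjacent terminals keep their connectivity. For arbitrary terminals $s,t$, the value $\lambda_H(s,t)$ is at least the minimum of $\lambda_H(c,c')$ along their tree path. Every edge of this path defines an $s$-$t$ cut of $G$, so this minimum is at least $\lambda_G(s,t)$.
\end{proof}

\section{Algorithm for Packing Arborescences}\label{sec:bfj}

To apply Lemma~\ref{lem:trees}, we need insertions in decreasing order of connectivity. We obtain them by merging two recursive solutions.

\begin{lemma}\label{lem:sequence}
Let $H$ be a tight instance with $m$ arcs and no nonterminals, and let its terminals satisfy $k_{t_1}\ge\dots\ge k_{t_q}$. In $m^{1+o(1)}$ time with high probability, we can find insertions of $t_1,\dots,t_q$, in this order, that build $H$ from $r$ and in which each $t_i$ pinches $k_{t_i}$ arcs.
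\end{lemma}
\begin{proof}
If $q=1$, pinch loops at $r$. Otherwise, let $A=\{r,t_1,\dots,t_h\}$ with $h=\lfloor q/2\rfloor$. Apply Theorem~\ref{thm:rooted} with terminals $t_1,\dots,t_h$ to get $\sigma$. Both $H(\sigma,A)$ and $H/A$ are tight instances without nonterminals, and we recurse on them.

Undo the insertions that were found for $H/A$. Each time, join the two trails that correspond to the two halves of a pinched arc. This gives a second transition system $\sigma^*$ for $A$. For each $i>h$, no trail of $\sigma^*$ with respect to $\{r,t_1,\dots,t_i\}$ is a loop at $t_i$.

Now return to $\sigma$, and make $t_{h+1},\dots,t_q$ terminals in turn. While $\sigma$ has a loop at $t_i$, this loop contains a transition with $\sigma(e)\ne\sigma^*(e)$. Swap $e$ with $g=\sigma^{-1}(\sigma^*(e))$. The two systems disagreed at both $e$ and $g$, and now they agree at $e$. So there are at most $m$ swaps over all $i$. By flagging the disagreements in the search trees, we find each swap in $O(\log m)$ time.

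When no loop at $t_i$ remains, Fact~\ref{fact:loop} shows that $t_i$ has been inserted by pinching $k_{t_i}$ arcs. At the end every vertex is a terminal, so the split graph is $H$. We append these insertions to the ones that build $H(\sigma,A)$.

The size of an instance is linear in the total degree of its terminals, and the recursion preserves these degrees. So each of the $O(\log m)$ depths has total size $O(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bfj}]
Compute all values $\lambda(r,v)$ from a Gomory--Hu tree. Attach to each $v\ne r$ a new terminal $v'$, with $\lambda(r,v)$ arcs in each direction. This gives a tight instance with at most $3m$ arcs. Apply Theorem~\ref{thm:rooted}, then Lemma~\ref{lem:sequence}, and then Lemma~\ref{lem:trees}. We get arc-disjoint arborescences of the split graph, with each $v'$ in at least $\lambda(r,v)$ of them.

Replace the arcs of each arborescence by their trails, delete the added arcs, and take a search tree from $r$. These trees are arc-disjoint. Each contains $v$ whenever the corresponding arborescence contained $v'$. By arc-disjointness, no vertex $v$ lies in more than $\lambda(r,v)$ of them.
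\end{proof}

\end{document}
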